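# Hawking's singularity theorem for Hölder continuous Geroch–Traschen metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hawking's singularity theorem for spacetime metrics that are Hölder continuous, with any positive exponent, and have locally square integrable first derivatives. The energy condition is distributional and the curvature need not be integrable. For $W^{1,p}_{\rm loc}$-metrics with $p>5n$, where $n$ is the dimension, we also obtain the sharp bound on the time separation from a Cauchy hypersurface. The two main tools are (1) an elliptic regularisation of the time separation, which replaces regularisation of the metric, and (2) a redshift estimate, by which the energy condition prevents timelike maximisers from turning null.

*MSC2020:* 83C75; 53C50, 35J62
*Keywords:* Singularity theorems, low regularity, Geroch–Traschen metrics, maximisers

## 1 Introduction

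Hawking's theorem [13] deduces timelike geodesic incompleteness from the strong energy condition and the presence of a contracting spacelike hypersurface. Its classical proof needs a twice differentiable metric. This leaves open whether the theorem detects a true singularity or only a loss of smoothness, a concern raised in [14, Sec. 8.4]. The natural setting for the question is the Geroch–Traschen class [8] of metrics with $L^2_{\rm loc}$-connection, in which the curvature is still a distribution.

The theorem has been extended to metrics of class $C^{1,1}$ [16] and $C^1$ [11], and to locally Lipschitz metrics by Calisti, Graf, Hafemann, Kunzinger and Steinbauer [5]. Braun and Sálamo Candal [4] developed comparison geometry in the Lipschitz class. Below it, Kunzinger, Reintjes, Steinbauer and Vega-González [15] treat $g\in W^{1,p}_{\rm loc}$ with $p>2n$ and Riemann tensor in $L^p_{\rm loc}$. That curvature assumption makes the metric $C^1$ in suitable coordinates and excludes thin shells and impulsive waves. There is also a synthetic Hawking theorem [6], whose curvature hypothesis is not known to follow from the distributional one below Lipschitz regularity. In Riemannian signature the corresponding implication is proved in [19].

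Here we consider
$$g\in C^{0,\alpha}_{\rm loc}\cap W^{1,2}_{\rm loc}\qquad\text{for some }\alpha\in(0,1), \tag{1.1}$$
a class containing $W^{1,p}_{\rm loc}$ for every $p>n$. For all such metrics we prove that a compact contracting hypersurface emits an incomplete timelike geodesic, with the sharp bound on its length (Theorem 5.4). For a contracting Cauchy hypersurface we prove that the sharp bound on the time separation holds unless a maximiser turns null, which again yields an incomplete geodesic. If $g\in W^{1,p}_{\rm loc}$ with $p>5n$, this alternative does not occur and the bound holds outright (Theorem 5.1).

Two obstacles arise. First, mollifying a metric of class (1.1) produces curvature errors that are small only in $L^1$, too weak for the worldvolume estimates of [5]. We therefore keep $g$ fixed and approximate the time separation by solutions of a uniformly elliptic equation. Their gradients are regular enough to be inserted into the distributional energy condition. The operator is a $p$-d'Alembertian, whose ellipticity was exploited in [2, 3]. Our gradient estimate passes from large to small scales in the spirit of [1], and our integrated Raychaudhuri inequality is modelled on [21].

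Second, below Lipschitz regularity there can be causal bubbles [7], and maximisers need not keep their causal character as they do in [12, 17]. For $p>5n$ we recover the causal character from the energy condition.

Two questions remain open. We do not know whether maximisers can turn null under the energy condition in the rest of the class (1.1), so the unconditional bound on the time separation is proved only for $p>5n$. We do not expect this exponent to be optimal. We also do not treat Geroch–Traschen metrics that fail to be Hölder continuous.

Section 2 discusses maximisers and the curvature hypotheses. Section 3 constructs the elliptic regularisation, and Section 4 contains the two estimates that use the energy condition. The singularity theorems are stated and proved in Section 5.

## 2 Preliminaries

Throughout, $M$ is a smooth connected manifold of dimension $n\ge2$, $m=n-1$, and $g$ is a time-oriented metric of signature $(-,+,\dots,+)$ satisfying (1.1). We fix a complete smooth Riemannian metric $h$. For causal vectors and covectors we put $|X|_g=\sqrt{-g(X,X)}$. A *flat chart* is one in which $g$ differs from the Minkowski metric by less than a small dimensional constant. Positive constants $c,C$ may change from line to line.

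### 2.1 Causality theory and maximisers

Causal curves are locally Lipschitz and future directed. We write $L_g$ for length, $\tau$ for time separation and $\tau_\Sigma=\sup_{x\in\Sigma}\tau(x,\cdot)$. A *maximiser* is a causal curve realising the time separation of its endpoints. A *$\Sigma$-maximiser* is a causal curve from $\Sigma$ to a point $q$ of length $\tau_\Sigma(q)$.

We use the following consequences of the limit curve theorem for continuous metrics [7, 22]. If $\Sigma$ is a smooth spacelike Cauchy hypersurface, then causal curves between two compact sets, or from $\Sigma$ to a compact set, have bounded $h$-length. Maximisers and $\Sigma$-maximisers then exist. If $\Sigma$ is a closed acausal smooth spacelike hypersurface, its Cauchy development $D(\Sigma)$ is open and has $\Sigma$ as a Cauchy hypersurface. Openness holds because a limit of inextendible causal curves missing $\Sigma$ cannot cross $\Sigma$ transversally.

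The *lift* of a causal curve $\gamma$ is $c(t)=(\gamma(t),L_g(\gamma|_{[t_0,t]}))$. It is null for the metric $G=g+(dx^n)^2$ on $M\times\mathbb R$. If $\gamma$ is a maximiser, no two points of $c$ are joined by a $G$-timelike curve, since its projection would be longer than the corresponding part of $\gamma$.

The next lemma is proved with exponent $\alpha/4$ in [17]. We need the exponent known from the Riemannian case [18].

**Lemma 2.1 (Regularity of maximisers).** *In a flat chart, the lift of a maximiser, parametrised by $t=x^0$, is of class $C^{1,\alpha/(2-\alpha)}$. On compact subsets of the chart the Hölder norm of its velocity is bounded in terms of that of $g$.*

*Proof.* Write $\dot c=(1,v)$. Let $E_t\subset\mathbb R^n$ be the ellipsoid of all $v'$ such that $(1,v')$ is causal at $c(t)$. It is close to the unit ball and $\alpha$-Hölder in $t$. For a unit vector $\xi$, let $v_\xi(t)\in\partial E_t$ be the point with outer normal $\xi$. On a short interval $I$ choose $\xi$ to minimise
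$$d=\frac1{|I|}\int_I\xi\cdot(v_\xi-v)\,dt .$$
Comparison with $-\xi$ gives $0\le d\le 1.1$. Since $v_\xi$ is the gradient of the support function of $E_t$, minimality implies that $v_\xi-v$ has mean $d\xi$. By uniform convexity, $|v_\xi-v|^2$ has mean at most $Cd$.

Hence there is a curve $\tilde c$ with velocity $(1,v_\xi-d\xi)$ and the same endpoints as $c|_I$. It satisfies $|\tilde c-c|\le C|I|\sqrt d$ and $G_{c(t)}(\dot{\tilde c},\dot{\tilde c})\le-d/2$. As it cannot be timelike, $d\le C(|I|\sqrt d)^\alpha$. The mean oscillation of $v$ on $I$ is therefore at most $C|I|^{\alpha/(2-\alpha)}$, and Campanato's criterion applies. ∎

We call a maximiser *timelike* if the tangent of this parametrisation is timelike everywhere, endpoints included. A family of timelike maximisers is *uniformly timelike* if their $g$-unit tangents lie in a compact subset of $TM$.

**Definition 2.2.** A *timelike geodesic* is a locally maximising unit speed $C^1$-curve. A timelike geodesic $\gamma:[0,\ell)\to M$ is *incomplete* if $\ell<\infty$ and $\dot\gamma$ is not contained in any compact subset of $TM$.

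For smooth metrics these are the usual notions. For Lipschitz metrics such a curve is an inextendible Filippov geodesic [17], as in [5].

For $R>0$ define the compact convex sets
$$K_x=\{\xi\in T_x^*M:\ |\xi|_h\le R,\ \ \xi(X)\ge|X|_g\text{ for all future causal }X\}.$$

**Lemma 2.3.** *Let $\Sigma$ be a smooth spacelike hypersurface.*

(i) *Every $\Sigma$-maximiser starts orthogonally to $\Sigma$.*

(ii) *Suppose that the points of an open set $O$ disjoint from $\Sigma$ are endpoints of a uniformly timelike family of $\Sigma$-maximisers. Then $\tau_\Sigma$ is locally Lipschitz on $O$, and for some $R$ we have $d\tau_\Sigma\in K$ a.e. on $O$. The analogous statement holds for $-\tau(\cdot,q)$ and maximisers from $O$ to $q\notin O$.*

*Proof.* (i) Let $\mathsf n$ be the unit normal at $\gamma(0)$. The coordinate segment in direction $\mathsf n$ from $\Sigma$ to $\gamma(t)$ has length $t|g(\dot\gamma(0),\mathsf n)|+o(t)$. Maximality forces equality in the reverse Cauchy–Schwarz inequality.

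(ii) Let $x,x'\in O$ be close. Follow the maximiser to $x$ backwards for proper time $C|x-x'|$ and join the resulting point to $x'$ by a coordinate segment. By Lemma 2.1 this segment is timelike if $C$ is large, depending only on the compact set of tangents. Thus $\tau_\Sigma(x')\ge\tau_\Sigma(x)-C|x-x'|$. The inequality $d\tau_\Sigma(X)\ge|X|_g$ follows from the reverse triangle inequality. ∎

### 2.2 Ricci and mean curvature bounds

Fix $\rho\in\mathbb R$. The energy condition is
$$\mathrm{Ric}(X,X)\ge-m\rho\,g(X,X)\quad\text{in distributions, for all smooth timelike }X. \tag{EC}$$
In coordinates $\mathrm{Ric}=\partial(\mathcal W(g)\partial g)+O(|\partial g|^2)$ with $\mathcal W$ smooth, so $\mathrm{Ric}$ acts continuously on compactly supported test fields in $C^0\cap W^{1,2}$. A causal field of this class is a limit of smooth timelike ones. The Ricci identity, integrated by parts, therefore turns (EC) into
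$$\int\Big(\operatorname{div}X\,\operatorname{div}(\varphi X)-\operatorname{tr}\big(\nabla X\circ\nabla(\varphi X)\big)\Big)\,d\mathrm{vol}_g\ \ge\ m\rho\int\varphi\,|X|_g^2\,d\mathrm{vol}_g \tag{2.1}$$
for all $0\le\varphi\in C_c^0\cap W^{1,2}$ and all causal $X\in C^0\cap W^{1,2}$ defined near the support of $\varphi$.

Let $\Sigma$ be a smooth spacelike hypersurface. We write $\mathcal H\le\beta$ if $\Sigma$ has a smooth defining function $\mathsf t$, with timelike gradient and increasing to the future, such that $\mathsf n=-\nabla\mathsf t/|d\mathsf t|_g$ satisfies $\operatorname{div}\mathsf n\le\beta$ a.e. near $\Sigma$. The slab bound of [5, Sec. 4] implies this, with $\mathsf t$ the flow parameter.

We always assume $\beta<0$, and $|\beta|>m\sqrt{|\rho|}$ if $\rho<0$. Put
$$T=\begin{cases} m/|\beta| &\text{if }\rho=0,\\[2pt] |\rho|^{-1/2}\coth^{-1}\big(|\beta|/(m\sqrt{|\rho|})\big)&\text{if }\rho<0,\\[2pt] \rho^{-1/2}\cot^{-1}\big(|\beta|/(m\sqrt\rho)\big)&\text{if }\rho>0.\end{cases} \tag{2.2}$$
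Let $\mathsf s$ solve $\mathsf s''=-\rho\mathsf s$ with $\mathsf s(0)=0$ and $\mathsf s'(0)=1$. Then $\mathsf s'^2+\rho\mathsf s^2=1$, $\mathsf s'>0$ on $[0,T]$, and $m\mathsf s'(T)/\mathsf s(T)=|\beta|$.

## 3 Elliptic regularisation of the time separation

Fix $q\in M$ and open sets $\Omega\Subset\Omega'\Subset M\setminus\{q\}$ with $\partial\Omega$ smooth. In this section and in Section 4.1 we assume that the points of $\Omega'$ are joined to $q$ by a uniformly timelike family of maximisers. Put $u=-\tau(\cdot,q)$. Choose $R$ so large that $K$ contains $du$ a.e. and also the covectors $-\dot\gamma^\flat$ of these maximisers.

On the open cone of timelike covectors containing $K_x$, the function $F_0=-\log|\xi|_g$ has positive definite Hessian in $\xi$. We extend it as follows. Split $\xi=(\xi_0,\xi')$ orthogonally with respect to a smooth future timelike vector field, put $\langle\xi\rangle^2=1+|\xi|_h^2$, and set
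$$Q=\Xi\Big(\sqrt{|\xi'|^2+\delta\langle\xi\rangle^2}-\xi_0\Big)+\Xi\big(\langle\xi\rangle-\delta^{-1}\big).$$
Here $\Xi$ is smooth and convex, vanishes exactly on $(-\infty,0]$, and is quadratic near $+\infty$. For small $\delta$, the set $\{Q=0\}$ is a compact neighbourhood of $K$ inside the cone. Outside it $\partial^2_\xi Q$ is positive definite, uniformly so at infinity.

Let $F=\chi(Q)F_0+\Lambda Q$, where $\chi$ is a cut-off of small support that equals $1$ near $0$, and $\Lambda$ is large. Then $F$ is a smooth function of $(x,g(x),\xi)$, equals $F_0$ near $K$, and satisfies $c\le\partial_\xi^2F\le C$. Define
$$A=\partial_\xi F,\qquad H=\Theta(F),\qquad \Theta(s)=\min(s,1)\,e^{\min(s,1)} .$$
The function $H$ is bounded, is Lipschitz in $\xi$, and has the sign of $F$. In charts,
$$|A(x,\xi)-A(x',\xi)|\le C\langle\xi\rangle\big(|x-x'|+|g(x)-g(x')|\big).$$

For $\varepsilon>0$ let $v=v_\varepsilon\in W^{1,2}(\Omega)$ solve
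$$\varepsilon\operatorname{div}A(x,dv)=H(x,dv)\ \text{ in }\Omega,\qquad v=u\ \text{ on }\partial\Omega. \tag{3.1}$$
A solution exists by Schauder's fixed point theorem, since $A$ is strongly monotone and $H$ is bounded. We use three standard regularity results.

- We can write $A(x,dv)=A(x,0)+a(x)\,dv$ with $a$ bounded and uniformly elliptic. So the Harnack inequality applies, and $\|v\|_{C^{0,\kappa}(\overline\Omega)}\le C/\varepsilon$ for some $\kappa>0$ [10, Thms. 8.17, 8.18, 8.29].
- Since $A$ is Hölder in $x$, bounded solutions of $\operatorname{div}A(x,dv)=f\in L^\infty$ satisfy interior $C^{1,\kappa}$-estimates [9].
- With $dv$ locally bounded and $g\in W^{1,2}_{\rm loc}$, difference quotients give $v\in W^{2,2}_{\rm loc}$.

**Lemma 3.1 (Approximate comparison).** *For each $L$ there is $C_1$ such that the following holds for small $\varepsilon$ and either choice of sign. Let $D\subset\Omega$ be open and let $\phi$ be $L$-Lipschitz on $\overline D$. Suppose that $\pm\nabla_h^2\phi\le kh$ in distributions on $D$, with $k\ge0$, and that*
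$$\pm H(x,d\phi)\ge C_1(\varepsilon^\alpha+\varepsilon k)\quad\text{a.e. in }D.$$
*Then $\max_{\overline D}\pm(v-\phi)\le\max_{\partial D}\pm(v-\phi)+\varepsilon$.*

*Proof.* We treat the upper sign, the other being symmetric. Replacing $g$ by its mollification at scale $\varepsilon$ splits the vector density $A(x,d\phi)\,d\mathrm{vol}_g$ as $a_1+a_2$, where $\operatorname{div}a_1\le C(\varepsilon^{\alpha-1}+k)$ and $|a_2|\le C\varepsilon^\alpha$.

Let $w=v-\phi-\max_{\partial D}(v-\phi)$ and $\lambda=\varepsilon^{1+\alpha}$. Test (3.1) with $\psi=(e^{w/\lambda}-1)_+$, extended by zero outside $D$. Monotonicity of $A$ gives
$$0\ge\int_{\{w>0\}}(\psi+1)\big(c\varepsilon^{-\alpha}|dw|^2-C|dw|\big)+\psi\big(H(x,d\phi)-C\varepsilon^\alpha-C\varepsilon k\big).$$
The first bracket is at least $-C\varepsilon^\alpha$. For large $C_1$ it follows that $\int\psi\le C$.

If $w>\varepsilon$ somewhere, the Hölder bound gives $w\ge\varepsilon/2$ on a ball in $D$ of radius $c\varepsilon^{2/\kappa}$. There $\psi\ge\exp(\varepsilon^{-\alpha}/2)-1$, which is impossible for small $\varepsilon$. ∎

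**Proposition 3.2 (Convergence of the regularisation).** *As $\varepsilon\to0$, we have $v\to u$ uniformly on $\overline\Omega$ and $\operatorname{dist}(dv,K)\to0$ locally uniformly in $\Omega$.*

*Proof.* **Step 1.** *Uniform convergence.* Let $\delta>0$ be small. Since $K$ is convex, a fine mollification $\phi_-$ of $(1+\delta)u$ satisfies $F(x,d\phi_-)\le-\delta/2$.

Let $\xi$ be the differential of a function touching $(1-\delta)u$ from below at $x$. Let $X$ be the initial unit tangent of the maximiser from $x$. As $u$ grows at unit rate along it, $\xi(X)\le1-\delta$. At $-X^\flat$ we have $F=0$ and $A=-X$, so convexity gives
$$F(x,\xi)\ge1-\xi(X)\ge\delta.$$
Consequently a fine inf-convolution $\phi_+$ of $(1-\delta)u$ is semiconcave and satisfies $F(x,d\phi_+)\ge\delta/2$ a.e. Apply Lemma 3.1 to $\phi_\pm$ on $\Omega$, and let first $\varepsilon$ and then $\delta$ tend to zero.

From now on we work in charts near a compact subset of $\Omega$.

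**Step 2.** *Estimates at scale $\varepsilon$.* Apply Lemma 3.1 to $\phi=C_2|x-y|$ on the annulus $C_3\varepsilon<|x-y|<r_0$. Here $r_0$ is fixed and small, $C_2$ is large, and then $C_3$ is large. By Step 1 the outer boundary contributes at most $v(y)$, so
$$v(x)\le\max_{\overline B_{C_3\varepsilon}(y)}v+C_2|x-y|+\varepsilon .$$
Thus $\max_{\overline B_{C_3\varepsilon}(y)}v+C\varepsilon-v$ is nonnegative on $B_{4C_3\varepsilon}(y)$. The Harnack inequality now bounds the oscillation of $v$ on $B_{C_3\varepsilon}(y)$ by $C\varepsilon$. Hence the rescalings $\varepsilon^{-1}(v(y+\varepsilon\,\cdot)-v(y))$ are locally bounded in $C^{1,\kappa}$. In particular $|dv|\le C$.

**Step 3.** *Second differences.* We claim that for small $r\ge\varepsilon$ and $|z|\le r/2$,
$$v(x_0+z)+v(x_0-z)-2v(x_0)\le C\big(|z|^2/r+\sqrt{\varepsilon r}+r^{1+\alpha}\big). \tag{3.2}$$
Put $\lambda=\sqrt{\varepsilon r}$ and $\delta=C_4(\sqrt{\varepsilon/r}+r^\alpha)$ with $C_4$ large. By Step 2 we may assume $\delta\le1/2$.

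Let $\xi_*$ minimise $F(x_0,\cdot)$, so that $F(x_0,\xi_*)\le-c$. Let $\sigma$ be the support function of the uniformly convex body $\{F(x_0,\cdot)\le0\}-\xi_*$. Then $c|x|\le\sigma(x)\le C|x|$ and $|\partial^2\sigma(x)|\le C/|x|$. Write $\tilde v=v-\xi_*\cdot x$, and let $\sigma_\lambda$ be the mollification of $\sigma$ at scale $\lambda$.

The function $\phi=\xi_*\cdot x-(1-\delta)\sigma_\lambda(x_0-x)$ satisfies $|\partial^2\phi|\le C/\lambda$. By convexity, $F(x,d\phi)\le-c\delta+Cr^\alpha$ on $B_r(x_0)$. Lemma 3.1 therefore gives a point $y\in\partial B_r(x_0)$ with
$$\tilde v(y)+\sigma(x_0-y)\le\tilde v(x_0)+C\delta r. \tag{3.3}$$

Next let $\Phi(s)=(1+\delta)s+r^{-1}(s-C_5r)_+^2$, where $\sigma\le C_5r$ on $B_{2r}(0)$. Consider $\phi=\xi_*\cdot x+\Phi(\sigma(x-y))$ on $\lambda<|x-y|<C_6r$. Now $|\partial^2\phi|\le C/\lambda$ and $F(x,d\phi)\ge c\delta-Cr^\alpha$. Fix $C_6$ large, independently of $C_4$. Then the bound $|dv|\le C$ shows that $v-\phi\le\tilde v(y)+C\lambda$ on the boundary of this annulus. Lemma 3.1 gives
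$$\tilde v(x_0\pm z)\le\tilde v(y)+\sigma(x_0\pm z-y)+C\delta r .$$
Together with (3.3) this proves (3.2).

For $|z|=s$ choose $r=s/\theta(s)$, where $\theta(s)=(\varepsilon/s)^{1/3}+s^{\alpha/3}$. The second difference is then at most $Cs\,\theta(s)$. If $\theta(s)>1/2$, this bound follows directly from Step 2.

**Step 4.** *Blow-up.* Let $x_\varepsilon\to x_0\in\Omega$. By Step 2, a subsequence of the rescalings at $x_\varepsilon$ converges in $C^1_{\rm loc}(\mathbb R^n)$ to a Lipschitz solution $w$ of $\operatorname{div}A(x_0,dw)=H(x_0,dw)$. It suffices to show that $dw\in K_{x_0}$.

Fix a unit vector $e$ and let $k_e=\min_{\xi\in K_{x_0}}\xi(e)$. By Step 3, the quotients $D_s=(v(x+se)-v(x))/s$ satisfy $D_{2s}\le D_s+C\theta(s)$. Sum over dyadic scales from $S\varepsilon$ to a scale in $[s_0,2s_0]$. Let $\varepsilon\to0$, use Step 1, and then let $s_0\to0$. This gives
$$w(x+Se)-w(x)\ge S\,(k_e-CS^{-1/3})\qquad(x\in\mathbb R^n,\ S\ge1). \tag{3.4}$$

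For $s>0$, the bounded function $f=w(\cdot+se)-w$ solves a uniformly elliptic equation $\operatorname{div}(a\,df)=b\cdot df$ with bounded coefficients. By the Harnack inequality for $f-\inf f$, there are arbitrarily large balls on which $f$ is arbitrarily close to its infimum. Using (3.4) with $S=js$ in such balls and letting $j\to\infty$, we get $\inf f\ge sk_e$. Thus $dw(e)\ge k_e$ for every $e$, as required. ∎

## 4 Curvature estimates

### 4.1 An integrated Raychaudhuri inequality

By Proposition 3.2, on any compact subset of $\Omega$ and for small $\varepsilon$, the differential $dv$ lies where $F=F_0<1$. There we put
$$N=|dv|_g^{-1},\qquad W=N\nabla v,\qquad y=\varepsilon^{-1}\log N .$$
These belong to $C^0\cap W^{1,2}$, and $W$ is a past directed unit field, bounded independently of $\varepsilon$. Equation (3.1) reads
$$\operatorname{div}(NW)=Ny,\qquad\text{or equivalently}\qquad \vartheta:=\operatorname{div}W=y-\varepsilon Wy. \tag{4.1}$$
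Proposition 3.2 also gives $c\le N\le1+o(1)$ locally uniformly. Testing (4.1) with a cut-off $\chi\ge0$ yields $\int\chi N\log N=O(\varepsilon)$. Hence
$$N\to1\quad\text{in }L^1_{\rm loc}(\Omega). \tag{4.2}$$

**Proposition 4.1.** *Assume* (EC) *and let $\mathsf s'>0$ on $[0,T']$. Let $\psi=\psi_\varepsilon:\Omega\to[0,T']$ be uniformly Lipschitz functions supported in a fixed compact set, with $W\psi\le1$ a.e. on $\{N\ge1\}$. Then*
$$w:=\big(\mathsf s(\psi)\,y-m\,\mathsf s'(\psi)\big)_+\to0\quad\text{in }L^1(\Omega).$$

*Proof.* The endomorphism $\nabla W$ takes values in $W^\perp$ and is symmetric there, so $\operatorname{tr}(\nabla W\circ\nabla W)\ge\vartheta^2/m$. Moreover, $\nabla_WW=\varepsilon(\nabla y+(Wy)W)$. Let $\langle\cdot,\cdot\rangle$ denote the positive definite form $g^{-1}+2W\otimes W$. Then (2.1) and (4.1) give
$$m\rho\int\varphi\le\int y\,W\varphi-\varepsilon\langle dy,d\varphi\rangle+\Big(1-\frac1m\Big)\varphi\,\vartheta^2 .$$
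Integrating the first term on the right by parts and using (4.1) again, we obtain
$$\int\varepsilon\langle dy,d\varphi\rangle+\varphi\Big(Wy+\frac{y^2}m+m\rho\Big)\le\int\varphi\big(\varepsilon|y|\,|Wy|+\varepsilon^2(Wy)^2\big). \tag{4.3}$$

Write $\mathsf s,\mathsf s'$ for $\mathsf s(\psi),\mathsf s'(\psi)$. Put $\mu=W\psi$ and $P=\mathsf s\,dy$, and take $\varphi=\mathsf s^2w^n$. All further computations are on $\{w>0\}$. There $y=(w+m\mathsf s')/\mathsf s>0$. Consequently $\mu\le1$, and
$$\varepsilon(1+w)/\mathsf s\le C\log N=o(1),\qquad |dw-P|\le C(1+w)/\mathsf s. \tag{4.4}$$
Using $\mathsf s'^2+\rho\mathsf s^2=1$, we compute
$$\mathsf s^2\Big(Wy+\frac{y^2}m+m\rho\Big)=\mathsf s\,Ww+\frac{w^2}m+(2-\mu)\mathsf s'w+(1-\mu)m .$$
Integration by parts and (4.1) give
$$\int\mathsf s\,w^n\,Ww=-\frac1{n+1}\int w^{n+1}\big(w+(\mu+m)\mathsf s'-\varepsilon P(W)\big).$$
Since $2-\mu\ge(\mu+m)/(n+1)$, the second term on the left of (4.3) is at least
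$$\int\Big(\frac1m-\frac1{n+1}\Big)w^{n+2}-C\varepsilon w^{n+1}|P| .$$
By (4.4), the first term is at least
$$\int n\varepsilon\mathsf s\,w^{n-1}|P|^2-C\varepsilon w^{n-1}(1+w)|P| ,$$
and the right-hand side is at most
$$\int C\varepsilon w^n(1+w)|P|+o(1)\,\varepsilon\mathsf s\,w^{n-1}|P|^2 .$$
Young's inequality absorbs the terms containing $P$ and leaves
$$\int w^{n+2}\le C\int\frac\varepsilon{\mathsf s}\,w^{n-1}(1+w)^4\le o(1)\int(1+w)^{n+2}.$$
Thus $w\to0$ in $L^{n+2}$, and hence in $L^1$. ∎

### 4.2 A redshift estimate

In this subsection $5n<p\le6n$ and $\alpha=1-n/p\in(4/5,5/6]$. Norms without subscript are Euclidean, and $B_r\subset\mathbb R^n$ is the ball of radius $r$ about the origin.

**Proposition 4.2.** *Let $g$ be smooth in a flat chart $B_9$. Suppose that a function $b$ with $\|b\|_{L^p}\le\Lambda$ satisfies $|\partial g|\le b$ and $\mathrm{Ric}(X,X)\ge-b^2|X|^2$ for all causal $X$. Then every unit speed timelike maximiser $\gamma$ contained in $B_5$ satisfies*
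$$\max|\gamma'|\le C(n,p,\Lambda)\,\min|\gamma'|.$$

The idea is to measure the time delay of translates of $\gamma$. The Ricci bound makes this delay almost superharmonic for a family of anisotropic Laplacians. Maximality bounds it from below on a hyperplane. A Hopf-type argument then bounds its normal derivative, which is the redshift.

*Proof.* **Step 1.** *Reduction.* Let $c$ be the lift of $\gamma$, parametrised by $t$, and let $L=\dot c$. It is a null pregeodesic of $G$, and $G$ satisfies the same bounds as $g$. By Morrey's inequality and Lemma 2.1, $L$ is bounded in $C^{0,2/3}$.

Call a vector spatial if its $t$-component vanishes. After splitting $\gamma$ into boundedly many pieces, we may assume that $L+Y$ is close to $\partial_t$ for a constant spatial unit vector $Y$. Then $w:=-G(L,Y)$ is close to $1$. Choose a $G$-orthonormal frame $e_A(t)$, $1\le A\le m$, of the spatial vectors orthogonal to $L$, bounded in $C^{0,2/3}$. For a parameter interval $I$ and small $(y,\zeta)\in\mathbb R\times\mathbb R^m$, set
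$$f(y,\zeta)=\int_I\big(G_{c+yY+\zeta^Ae_A}-G_c\big)(L,L)\,\frac{dt}w .$$
The geodesic equation gives
$$\frac d{dt}\log\big(w\,dt(\gamma')\big)=-\frac{\partial_YG(L,L)}{2w}.$$
So it suffices to prove $\partial_yf(0)\ge-C$ and $\partial_yf(0)\le C$, uniformly in $I$. We prove the first inequality. The same argument applied to $f(-y,\zeta)$ proves the second.

For small $z>0$ put
$$s=z^{6/5},\qquad\Gamma=z^{\alpha-1}\le z^{-1/5},\qquad E=\Gamma z^{7/5}=z^{\alpha+2/5}\ge z^{4/3}.$$
A tilde on $L$, $e_A$ or $w$ denotes mollification in $t$ at scale $z$, after constant extension beyond $I$. It changes these quantities by $O(z^{2/3})$ and makes their derivatives $O(z^{-1/3})$.

We will use the following bound, valid for $z^2\le s'\le z$:
$$\int_I\int_{|y|,|\zeta|\le2}b^j\big(c+s'yY+z\zeta^A\tilde e_A\big)\,dy\,d\zeta\,dt\le C\Gamma^j\qquad(j=1,2). \tag{4.5}$$
Indeed, $b$ does not depend on $x^n$. For fixed $t$, the image of $dy\,d\zeta$ in the variables $x^1,\dots,x^{n-1}$ has density at most $C/(s'z^{n-2})\le Cz^{-n}$. Hölder's inequality gives (4.5).

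Finally, let $\phi=c_0(1-|\zeta|^2)_+$ have integral one, and let $\phi_1=\frac{c_0}4(1-|\zeta|^2)_+^2$. Then $\nabla\phi_1=-\zeta\phi$.

**Step 2.** *Maximality implies*
$$\int f(0,z\zeta)\,\phi(\zeta)\,d\zeta\ge-CE. \tag{4.6}$$
Put $\ell=z^{3/5}$ and $D=C_1z^{7/5}$. Fix $|\zeta|\le1$, let $\delta(t)=z\zeta^A\tilde e_A(t)$, and define
$$j(t)=\sup_{|y|\le D}|G_{c+\delta+yY}-G_{c+\delta}|,\qquad Q=\frac{G_{c+\delta}(L+\dot\delta,L+\dot\delta)+C_2(j+z^{4/3})}{2w}.$$
Both $\dot\delta$ and $Q$ are $O(z^{2/3})$. Expanding the squared velocity shows that, for large $C_2$ and small $z$, every curve $c+\delta+y(t)Y$ with $|y|\le D$ and $\dot y=Q$ is timelike.

Let $I'$ be $I$ with an interval of length $\ell$ removed at each end. We claim that $\int_{I'}Q\ge-D$. Otherwise there is $[t_1,t_2]\subset I'$ on which a primitive $y$ of $Q$ runs from $D/2$ to $-D/2$ and stays between these values. Continue $\delta$ and $y$ affinely from $[t_1,t_2]$ so that they vanish at $t_1-\ell$ and $t_2+\ell$. On the two added intervals,
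$$\dot y=\tfrac12C_1z^{4/5},\qquad|\dot\delta|\le Cz^{2/5},\qquad|G_c(L,\dot\delta)|\le Cz^{2/5}\ell^{2/3}=Cz^{4/5},$$
and the metric differs from $G_c$ by $O(z^{4/5})$. The squared velocity there is at most $(C-wC_1+o(1))z^{4/5}$, which is negative for large $C_1$. We have joined two points of $c$ by a timelike curve, a contradiction.

Now average the claim against $\phi$. The term $G_c(L,\dot\delta)$ is odd in $\zeta$ and drops out. By (4.5), $j$ contributes at most $CD\Gamma\le CE$. The remaining differences from $\frac12f(0,z\zeta)$ are $O(z^{4/3}+z^{5\alpha/3}+\ell z^\alpha)=O(E)$. This proves (4.6).

**Step 3.** *Use of the Ricci bound.* Let $\sigma(y)=12y(1-y)$ and $\omega(y)=y\int_y^1\sigma$ on $[0,1]$, both extended by zero. Then $\int y\sigma=1$, $0\le\omega\le C\sigma$, and
$$\omega''=-(2\sigma+y\sigma')+2\delta_0, \tag{4.7}$$
where $\delta_0$ is the Dirac mass. We claim that
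$$\iint f(sy,z\zeta)\,\big(\tfrac65\,\omega''\phi+\sigma\,\Delta\phi_1\big)\le CE. \tag{4.8}$$

Let $0\le\chi\le1$ vanish at the ends of $I$, equal $1$ at distance at least $z^{1/2}$ from them, and satisfy $|\dot\chi|\le Cz^{-1/2}$. In the definition of $f$, replace $L,e_A,1/w$ by $\tilde L,\tilde e_A,\chi/\tilde w$. This changes $f(sy,z\zeta)$ by $O(z^{5\alpha/3}+z^{\alpha+1/2})=O(E)$.

Write $P=c+syY+z\zeta^A\tilde e_A$, and let $[\Phi]$ be the integral of $\chi\Phi/\tilde w$ over $(t,y,\zeta)$, with fields evaluated at $P$. After integration by parts, (4.8) becomes
$$\Big[a_1\sum_A\partial^2_{\tilde e_A}G(\tilde L,\tilde L)+2a_2\,\partial_Y^2G(\tilde L,\tilde L)\Big]\le CE,\qquad a_1=z^2\sigma\phi_1,\quad 2a_2=\tfrac65s^2\omega\phi. \tag{4.9}$$

The vectors $\hat L=\tilde L+Cz^{2/3}\partial_t$ and $S=\tilde w(\tilde L+Y)$ are future causal at $P$. Let $a_3$ be $Cs^4z^{-2}$ times a fixed cut-off that equals $1$ for $|y|,|\zeta|\le1$ and is supported in $|y|,|\zeta|\le2$. Then $a_2^2\le a_1a_3$. Completing the square gives
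$$a_1\mathrm{Ric}(\hat L,\hat L)+2a_2\mathrm{Ric}(\hat L,S)+a_3\mathrm{Ric}(S,S)\ge-C(a_1+a_3)b^2. \tag{4.10}$$

Recall that
$$2\,\mathrm{Ric}_{ij}=G^{kl}\big(\partial_k\partial_iG_{lj}+\partial_k\partial_jG_{li}-\partial_k\partial_lG_{ij}-\partial_i\partial_jG_{kl}\big)+O(b^2).$$
Along $c$ we have $G^{-1}=\sum e_A\otimes e_A-L\otimes\underline L-\underline L\otimes L$, where $\underline L-Y/w$ is a combination of $L$ and the $e_A$. Replace $G^{-1}$ at $P$ by this expression with mollified frame and coefficients, and replace $\hat L$ by $\tilde L$. We obtain
$$\begin{aligned}
2\,\mathrm{Ric}(\hat L,\hat L)&=-\textstyle\sum_A\partial^2_{\tilde e_A}G(\tilde L,\tilde L)+k\,\partial_{\tilde L}\partial G+r\,\partial^2G+O(b^2),\\
2\,\mathrm{Ric}(\hat L,S)&=-\partial_Y^2G(\tilde L,\tilde L)+k\,\partial_{\tilde L}\partial G+k\,\partial_{\tilde e_A}\partial G+r\,\partial^2G+O(b^2),\\
2\,\mathrm{Ric}(S,S)&=k\,\partial^2G+r\,\partial^2G+O(b^2).
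\end{aligned}$$
Here $k$ stands for bounded coefficients depending only on $t$, with $|\dot k|\le Cz^{-1/3}$. The letter $r$ stands for coefficients with
$$|r|\le Cz^{2/3},\qquad|\partial_tr|\le C(b+z^{-1/3}),\qquad|\partial_{y,\zeta}r|\le Czb.$$

For any function $\Phi$,
$$\partial_{\tilde e_A}\Phi=z^{-1}\partial_{\zeta^A}(\Phi\circ P),\qquad\partial_Y\Phi=s^{-1}\partial_y(\Phi\circ P),$$
$$\partial_{\tilde L}\Phi=\partial_t(\Phi\circ P)+O(z^{2/3}/s)\,\partial_{y,\zeta}(\Phi\circ P).$$
The last coefficient is affine in $\zeta$, and $z^{2/3}/s=z^{-8/15}$. We now integrate by parts once and use (4.5). For any fixed Lipschitz function $a(y,\zeta)$ supported in $|y|,|\zeta|\le2$, this gives
$$\big|[ak\,\partial_{\tilde L}\partial G]\big|+\big|[ar\,\partial^2G]\big|+\big|[ab^2]\big|\le C\big(\Gamma z^{-8/15}+\Gamma^2z^{-1/5}\big)\le C\Gamma z^{-8/15},$$
$$\big|[ak\,\partial_{\tilde e_A}\partial G]\big|\le C\Gamma/z,\qquad\big|[ak\,\partial^2G]\big|\le C\Gamma/s .$$
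By (4.10), the left-hand side of (4.9) is therefore at most
$$C\Gamma\big(z^{22/15}+s^2/z+s^3/z^2\big)\le C\Gamma z^{7/5}=CE.$$

**Step 4.** *Conclusion.* Define
$$\mathcal M(z)=\frac1s\iint f(sy,z\zeta)\,\sigma(y)\phi(\zeta)\,dy\,d\zeta .$$
Differentiating the rescaled kernel and using (4.6)–(4.8), we get
$$z\mathcal M'(z)=\frac1s\iint f(sy,z\zeta)\Big(\tfrac65(\omega''-2\delta_0)\phi+\sigma\Delta\phi_1\Big)\le\frac{CE}s=Cz^{\alpha-4/5}$$
for $z\le z_0(n,p,\Lambda)$. Since $f$ is smooth, $f(0)=0$, $\phi$ is even and $z^2/s\to0$, we have $\mathcal M(0+)=\partial_yf(0)$. As $\alpha>4/5$, integration yields $\partial_yf(0)\ge\mathcal M(z_0)-C\ge-C$. ∎

**Corollary 4.3 (Maximisers do not turn null).** *Let $g\in W^{1,p}_{\rm loc}$ with $p>5n$ satisfy* (EC). *Let $\gamma:[0,a]\to M$ be a regular $C^1$-curve that is a timelike maximiser on $[0,a']$ for every $a'<a$. Then $\dot\gamma(a)$ is timelike.*

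*Proof.* We may assume that $p\le6n$ and that $\gamma$ lies in the ball $B_1$ of a flat chart $B_{10}$. Extend $g$ to $\mathbb R^n$, keeping it close to the Minkowski metric. Its mollifications $g_k=g*\varrho_{1/k}$ are then globally hyperbolic, and their causal curves between points of $B_1$ stay in $B_5$.

Let $b_k(x)^2$ be a large multiple of the mean of $1+|\partial g|^2$ over $B_{1/k}(x)$. Then $b_k$ is bounded in $L^p(B_9)$ and $|\partial g_k|\le b_k$. If $X$ is $g_k(x)$-causal, the field
$$\tilde X(x')=\big(g(x')^{-1}g_k(x)\big)^{1/2}X$$
is $g$-causal. Test (EC) for $\tilde X$ against $\varrho_{1/k}(x-x')\,dx'$. In the divergence term, freeze the coefficient $\mathcal W(g)\tilde X\tilde X$ at $\mathcal W(g_k(x))XX$. By Poincaré's inequality the error is $O(b_k^2|X|^2)$. The frozen term is the second order part of $\mathrm{Ric}[g_k](X,X)$ at $x$. After increasing the constant in $b_k$, Proposition 4.2 thus applies to $g_k$, uniformly in $k$.

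Let $u_k$ be the $g_k$-time separation from $\gamma(0)$. A unit speed maximiser of length at least $\delta$ between points of $B_1$ has Euclidean speed at most $C/\delta$ somewhere. By Proposition 4.2 such a bound holds everywhere along it. Hence the functions $\max(u_k,\delta)$ are equi-Lipschitz on $B_1$, and a subsequence of $u_k$ converges uniformly to some $u_\infty$. These maximisers are $g$-timelike for large $k$, so $u_\infty\le\tau(\gamma(0),\cdot)$.

On $\{u_\infty>\delta\}$ we have $du_\infty\in K$ a.e., with $R=R(\delta)$. Moreover $u_\infty\circ\gamma>0$ on $(0,a)$, because compact timelike segments of $\gamma$ are $g_k$-timelike for large $k$. It follows that $(u_\infty\circ\gamma)'\ge|\dot\gamma|_g$ a.e., and also that $(u_\infty\circ\gamma)'\ge c$ a.e. on $[a/2,a)$. Maximality gives $u_\infty(\gamma(t))\le L_g(\gamma|_{[0,t]})$, so the first inequality is an equality. Therefore $|\dot\gamma|_g\ge c$ on $[a/2,a]$. ∎

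## 5 Hawking's singularity theorem

### 5.1 The globally hyperbolic case

**Theorem 5.1 (Hawking singularity theorem, I).** *Let $(M,g)$ be a spacetime with $g\in C^{0,\alpha}_{\rm loc}\cap W^{1,2}_{\rm loc}$, $\alpha>0$, satisfying* (EC). *Let $\Sigma$ be a smooth spacelike Cauchy hypersurface with $\mathcal H\le\beta<0$, and let $T$ be given by* (2.2).

(a) *Either $\sup_M\tau_\Sigma\le T$, or some $\Sigma$-maximiser has a null tangent and there is an incomplete timelike geodesic of length at most $T$ starting orthogonally from $\Sigma$.*

(b) *If $g\in W^{1,p}_{\rm loc}$ for some $p>5n$, then $\sup_M\tau_\Sigma\le T$.*

We need two preparatory results.

**Proposition 5.2 (Focusing).** *Under the general assumptions of Theorem 5.1, let $q\in J^+(\Sigma)\setminus\Sigma$. If all $\Sigma$-maximisers to $q$ are timelike, then $\tau_\Sigma(q)\le T$.*

*Proof.* Suppose that $\tau_0:=\tau_\Sigma(q)>T$. Choose $T'\in(T,\tau_0)$ with $\mathsf s'>0$ on $[0,T']$. Put
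$$b=m\mathsf s'(T')/\mathsf s(T')<|\beta|,\qquad\delta=(\tau_0-T')/2.$$
Let $Z$ be the union of all $\Sigma$-maximisers to $q$, and let $Z'=\{x\in Z:\tau(x,q)\ge\delta/2\}$. Both sets are compact by Lemma 2.1.

**Step 1.** *Localisation.* Let $x_j\to x\in Z'$. Varying the initial part of a timelike maximiser shows that $x_j\in J^-(q)$ for large $j$ and that $\liminf\tau(x_j,q)\ge\tau(x,q)$. So any maximisers from $x_j$ to $q$ subconverge in $C^1$ to a maximiser from $x$ to $q$. The limit is the final part of a $\Sigma$-maximiser to $q$, and is therefore timelike.

The same argument applies to $\Sigma$-maximisers ending at $x_j$. If $x\in\Sigma$, they are short, and uniformly timelike by Lemmas 2.1 and 2.3(i). Consequently $Z'$ has a neighbourhood $\Omega'$ to which Section 3 applies, and Lemma 2.3(ii) applies to $\tau_\Sigma$ on the part of $\Omega'$ to the future of $\Sigma$.

Let $u=-\tau(\cdot,q)$. Define $\bar u=\tau_\Sigma$ on $J^+(\Sigma)$ and $\bar u=C\mathsf t$ to the past of $\Sigma$. After shrinking $\Omega'$ and taking $C$ large, $\bar u$ is Lipschitz and satisfies $d\bar u(X)\ge|X|_g$ a.e. for future causal $X$. Moreover, the excess
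$$\mathcal E=\tau_0+u-\bar u$$
is nonnegative on $\Omega'$ and vanishes exactly on $Z\cap\Omega'$. Choose a smooth domain $\Omega$ with $Z'\subset\Omega\Subset\Omega'$, and let $v$ solve (3.1).

**Step 2.** *Bound on the expansion.* For large $\Lambda$, the function $-u-\delta-\Lambda\mathcal E$ is negative on $\partial\Omega$. On $Z\cap\Sigma$ it equals $\tau_0-\delta>T'$. Let $\psi$ be the truncation to $[0,T']$ of
$$-v-\delta-\Lambda(\tau_0+v-\bar u).$$
By Proposition 3.2, for small $\varepsilon$ these functions are uniformly Lipschitz and supported in a fixed compact set. They equal $T'$ on a fixed neighbourhood $O\Subset\Omega$ of $Z\cap\Sigma$.

Since $Wv=-1/N$ and $W\bar u\le-1$, we have $W\psi\le1$ where $N\ge1$. Proposition 4.1 gives
$$(y-b)_+\to0\quad\text{in }L^1(O). \tag{5.1}$$

**Step 3.** *Comparison with the mean curvature.* Shrink $O$ so that $\mathsf t$ is defined on $\overline O$ and $\operatorname{div}\mathsf n\le\beta$ there. On $\overline O\cap\{\mathsf t\ge0\}$, the function $\tau_0+u=\mathcal E+\bar u$ vanishes only on $Z\cap\Sigma$. For a fixed small $\delta'>0$ and small $\varepsilon$, the function
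$$\varphi=\mathsf t_+\,(\delta'-\tau_0-v)_+$$
therefore has compact support in $O$. It converges uniformly to a nonzero function $\varphi_0\ge0$.

Put $X=NW+\mathsf n$. The reverse Cauchy–Schwarz inequality gives
$$X\mathsf t\le(1-N)\,|d\mathsf t|_g,\qquad-Xv\le1-1/N .$$
Hence $\limsup\int X\varphi\le0$ by (4.2). On the other hand, $\operatorname{div}X\le Ny+\beta$ by (4.1). Together with (4.2) and (5.1) this yields
$$\liminf\int X\varphi=\liminf\Big(-\int\varphi\operatorname{div}X\Big)\ge(|\beta|-b)\int\varphi_0>0,$$
a contradiction. ∎

**Lemma 5.3 (Limits of maximisers).** *Let $\Sigma$ be a smooth spacelike hypersurface. Let $\gamma_j:[0,a_j]\to M$ be $\Sigma$-maximisers, parametrised by $h$-arclength, that start in a compact subset of $\Sigma$ and satisfy $\limsup L_g(\gamma_j)\le T$. Suppose that $a_j\to\infty$ or $\min|\dot\gamma_j|_g\to0$. Then an incomplete timelike geodesic of length at most $T$ starts orthogonally from $\Sigma$. If* (EC) *holds and $g\in W^{1,p}_{\rm loc}$ with $p>5n$, this geodesic has no future endpoint.*

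*Proof.* By Lemma 2.1, a subsequence converges in $C^1_{\rm loc}$ to a causal curve $\gamma$. By Lemma 2.3(i), $\gamma$ is nonconstant and starts orthogonally from $\Sigma$. Either it is defined on $[0,\infty)$, or it is defined on a compact interval and has a null tangent. Let $[0,a)$ be the maximal initial interval on which $\dot\gamma$ is timelike.

For $t<t'<a$ and large $j$, a timelike curve joins $\gamma(t)$ to $\gamma_j(t')$. Hence $\tau_\Sigma(\gamma(t))\le L_g(\gamma_j|_{[0,t']})$. Letting $j\to\infty$ and then $t'\downarrow t$, we see that $\gamma|_{[0,t]}$ is a $\Sigma$-maximiser.

The length of $\gamma|_{[0,a)}$ is at most $T$. Whether or not $a$ is finite, it follows that $\inf_{[0,a)}|\dot\gamma|_g=0$. The unit speed parametrisation is thus an incomplete timelike geodesic. Under the additional hypotheses, Corollary 4.3 forces $a=\infty$, and a causal curve of infinite $h$-length has no endpoint. ∎

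*Proof of Theorem 5.1.* (a) Suppose that $\tau_\Sigma(q)>T$. On a $\Sigma$-maximiser to $q$ choose points $q_j$ with $\tau_\Sigma(q_j)$ strictly decreasing to $T$. By Proposition 5.2, each $q_j$ is the endpoint of a $\Sigma$-maximiser with a null tangent. These curves start in the compact set $J^-(q)\cap\Sigma$, so Lemma 5.3 applies.

(b) By Lemma 2.3(i) and Corollary 4.3, every $\Sigma$-maximiser is timelike. Now apply Proposition 5.2. ∎

*Remark (Earlier results).* Part (b) contains the Lipschitz theorem of [5]. The second alternative in (a) is also excluded whenever $g$ becomes Lipschitz after local $C^1$-changes of coordinates, by [17]. This covers the metrics of [15], with the mean curvature bound understood as in Section 2.2.

*Remark (An example).* Let $\mu$ be a $d$-regular Cantor measure of mass $4\pi$ on the round sphere $(S^2,h_0)$, where $0<d<1$. Solve $1-\Delta f=\mu$ and put $g=-dt^2+t^2e^{2f}h_0$ for $t<0$. This metric lies in $C^{0,d}_{\rm loc}\cap W^{1,p}_{\rm loc}$ for $p<(2-d)/(1-d)$ and satisfies (EC) with $\rho=0$. It is not Lipschitz and its curvature has a singular part, so neither [5] nor [15] applies. It belongs to the class (1.1) for every $d$, and part (b) applies for $d>13/14$. The slices $\{t=\text{const}\}$ attain the bound $T$.

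### 5.2 The non-globally hyperbolic case

**Theorem 5.4 (Hawking singularity theorem, II).** *Let $(M,g)$ be a spacetime with $g\in C^{0,\alpha}_{\rm loc}\cap W^{1,2}_{\rm loc}$, $\alpha>0$, satisfying* (EC). *Let $\Sigma$ be a smooth compact spacelike hypersurface with $\mathcal H\le\beta<0$. Then there is an incomplete future directed timelike geodesic that starts orthogonally from $\Sigma$ and has length at most $T$. If $g\in W^{1,p}_{\rm loc}$ for some $p>5n$, it can be chosen inextendible even as a continuous curve.*

*Proof.* We may assume that $\Sigma$ is connected. Choose a smooth metric $\hat g$ with strictly wider light cones than $g$ for which $\Sigma$ is still spacelike [7]. After passing to a covering [20, Prop. 14.48] and lifting $h$, we may assume that $\Sigma$ is $\hat g$-achronal, and hence $g$-acausal. Put $D^+=D^+_g(\Sigma)$. Causal curves from $\Sigma$ to a point of $D^+$ lie in $D^+$. So $\tau_\Sigma$ is the same on $D^+$ whether it is computed in $M$ or in $D(\Sigma)$.

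It suffices to find a sequence as in Lemma 5.3. Suppose that there is none. Then for some $T'>T$, the $\Sigma$-maximisers in $D^+$ of length at most $T'$ have bounded $h$-length and are uniformly timelike. By Proposition 5.2, applied in $D(\Sigma)$, the function $\tau_\Sigma$ takes no value in $(T,T']$ on $D^+$. Since it takes all intermediate values along a $\Sigma$-maximiser, $\tau_\Sigma\le T$ on $D^+$.

It follows that $\overline{D^+}$ is compact. By Lemma 2.3(ii), for some $R$ we have $d\tau_\Sigma\in K$ a.e. on $D^+\setminus\Sigma$. Choose a smooth metric $g'$ whose cones lie strictly between those of $g$ and $\hat g$. If they are close enough to those of $g$, then $\xi(X)\ge c|X|_h$ over $\overline{D^+}$ for all $\xi\in K$ and all future $g'$-causal $X$. Consequently every $g'$-causal curve in $D^+$ has $h$-length at most $T/c$.

As $g$-causal curves are $g'$-timelike, [20, Lem. 14.51] gives $\overline{D^+_{g'}(\Sigma)}\subset D^+$. If the Cauchy horizon $H^+_{g'}(\Sigma)$ is nonempty, it contains a past inextendible null generator [20, Prop. 14.53]. If it is empty, $D^+_{g'}(\Sigma)$ contains a future inextendible timelike curve. In both cases $D^+$ contains a $g'$-causal curve of infinite $h$-length, a contradiction. ∎
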